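\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{P}}}
\DeclareMathOperator{\spt}{spt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Explicit exponents in the Elekes--R\'onyai problem for Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the size of $f(A\times B)$, where $A,B\subset\R$ are Borel sets of Hausdorff dimension $s$, and $f$ is a real analytic function which is not locally of the form $h(a(x)+b(y))$. Raz and Zahl proved that $\Hd f(A\times B)\geq s+c$ for an unspecified $c=c(s)>0$. We show that $\Hd f(A\times B)\geq \tfrac43 s$ for $s\leq\tfrac23$, which matches the exponent of Raz, Sharir and Solymosi for finite sets. We also obtain the bound $s(2-s)$ for $s\geq\tfrac23$.

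If $A$ and $B$ also have packing dimension $s$, we go past the exponent $\tfrac43$. In this case $f(A\times B)$ has dimension at least $2s-\tfrac13$ for $s\leq\tfrac23$, and positive Lebesgue measure for $s>\tfrac23$. Both results come from one incidence theorem for curves with restricted directions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Elekes--R\'onyai problem}
Let $f$ be a real polynomial in two variables which has neither of the forms $h(a(x)+b(y))$ and $h(a(x)b(y))$. Elekes and R\'onyai \cite{ER} proved that $|f(A\times B)|$ is superlinear in $n$ for sets $A,B\subset\R$ of cardinality $n$. Raz, Sharir and Solymosi \cite{RSS} used point-curve incidences to obtain the lower bound $n^{4/3}$, and Solymosi and Zahl \cite{SZ} improved this to $n^{3/2}$.

This paper concerns the same question for Hausdorff dimension. Let $f$ be real analytic on an open rectangle $\Omega=\Omega_1\times\Omega_2\subset\R^2$, and write
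\[
\mathcal{K}_f:=(f_xf_y)^3\,\partial_x\partial_y\log|f_x/f_y|.
\]
This is a polynomial in the derivatives of $f$, so it is analytic on $\Omega$. We call $f$ \emph{special} if $\mathcal{K}_f\equiv0$. A special function has the form $h(a(x)+b(y))$ near every point where $f_xf_y\neq 0$. For the remaining functions, the following is known.

\begin{theorem}[Raz--Zahl \cite{RZ}]
For every $s\in(0,1)$ there exists $c>0$ with the following property. If $f$ is not special, and $A\subset\Omega_1$, $B\subset\Omega_2$ are Borel sets of Hausdorff dimension at least $s$, then $\Hd f(A\times B)\geq s+c$.
\end{theorem}

The proof rests on Shmerkin's nonlinear version of Bourgain's projection theorem \cite{Sh}, and gives no explicit value for $c$. This leaves the problem of finding explicit exponents, comparable to those for finite sets. Pham \cite{Ph} obtained explicit bounds for sets of large dimension by using Fourier integral operators. Demeter and O'Regan \cite{DO} proved estimates of Szemer\'edi--Trotter strength for sum-product type problems which reduce to incidences with straight lines. To our knowledge, no explicit value of $c$ was known for general $f$ and any $s\leq\tfrac12$. Our first result gives one for every $s$.

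\begin{theorem}\label{t:main}
Assume that $f$ is not special. Let $A\subset\Omega_1$ and $B\subset\Omega_2$ be Borel sets of Hausdorff dimension at least $s\in(0,1)$. Then
\[
\Hd f(A\times B)\geq
\begin{cases}
\tfrac43 s, & s\in(0,\tfrac23],\\
s(2-s), & s\in[\tfrac23,1).
\end{cases}
\]
\end{theorem}

For $s$ close to $1$, the Fourier-analytic bounds are stronger than the second case. Theorem \ref{t:main} follows from a single-scale energy estimate, Proposition \ref{p:energy}.

\begin{example}
The function $f(x,y)=x^2+y^2-2cxy$ is not special for $0<|c|<1$. Consequently, if two sets of dimension $s\leq\tfrac23$ lie on lines which are neither parallel nor orthogonal, then the distances between them form a set of dimension at least $\tfrac43s$. This is the continuous counterpart of the main result of \cite{SSS}.
\end{example}

\subsection{A variant for regular sets}
Even if the bound $\tfrac43s$ persisted beyond $s=\tfrac23$, it would only give full dimension at $s=\tfrac34$. We can do better when the Hausdorff and packing dimensions agree, as they do for Ahlfors regular sets.

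\begin{theorem}\label{t:regular}
Assume that $f$ is not special. Let $A\subset\Omega_1$ and $B\subset\Omega_2$ be Borel sets with $\Hd A=\Pd A=\Hd B=\Pd B=s$.
\begin{enumerate}
\item[(a)] If $s>\tfrac23$, then $f(A\times B)$ has positive Lebesgue measure.
\item[(b)] If $0<s\leq\tfrac23$, then $\Hd f(A\times B)\geq 2s-\tfrac13$.
\end{enumerate}
\end{theorem}

This improves on Theorem \ref{t:main} for all $s>\tfrac12$, and at $s=\tfrac23$ it reaches the exponent $\tfrac32$ of Solymosi and Zahl. The gain comes from counting incidences on the Fourier side. In Theorem \ref{t:main} we count incidences between $s$-dimensional sets of differences. In Theorem \ref{t:regular} these are replaced by $(1-s)$-dimensional sets of frequencies, which are smaller when $s>\tfrac12$.

\begin{remark}
We do not determine the optimal exponents. In particular, we do not know whether the bound $\tfrac32s$ holds for $s<\tfrac23$, or whether the assumption on packing dimension can be dropped from Theorem \ref{t:regular}.
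\end{remark}

\subsection{An incidence theorem}
We need some terminology to state the incidence bound behind both theorems. Finite sets may contain repeated elements, which are counted with multiplicity.

\begin{definition}[Quasi-product]
A finite set $X\subset\R$ is a \emph{Katz--Tao $(\delta,s,C)$-set} if $|X\cap I|\leq C(|I|/\delta)^s$ for all intervals $I$ of length $|I|\geq\delta$. For $t\in[s,s+1]$, a \emph{$(\delta,s,t,C)$-quasi-product} is a set of the form
\[
P=\bigcup_{x\in X}\{x\}\times U_x\subset[0,1)^2,
\]
where $X$ is a Katz--Tao $(\delta,s,C)$-set, and each $U_x$ is a Katz--Tao $(\delta,t-s,C)$-set. The sets $\{x\}\times U_x$ are the \emph{columns} of $P$. A point $(x,u)$ lies \emph{above} an interval $I$ if $x\in I$.
\end{definition}

\begin{definition}[Admissible family]
A family $\{F_p\}_{p\in P}\subset C^2([-2,3])$ is \emph{$C$-admissible} if the following hold for all $p=(x,u)$ and $p'=(x',u')$ in $P$, and all $y\in[-2,3]$:
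\begin{enumerate}
\item[(A1)] $\|F_p-F_{p'}\|_{C^2}\leq C|p-p'|$.
\item[(A2)] $|x-x'|\leq C\big(|F_p(y)-F_{p'}(y)|+|F_p'(y)-F_{p'}'(y)|\big)$.
\item[(A3)] $|u-u'|\leq C\big(|F_p(y)-F_{p'}(y)|+|x-x'|\big)$.
\end{enumerate}
\end{definition}

The model case is $F_{(x,u)}(y)=u+xy$, a family of lines with slopes restricted to $X$. For $s\in(0,1]$ and $t\in[s,s+1]$ with $t<2$, put
\begin{equation}\label{theta}
q:=\min\Big\{1,\frac{2-t}{s}\Big\}\quad\text{and}\quad\theta(s,t):=\max\Big\{\frac s2,\frac{t}{2+q}\Big\}.
\end{equation}
We will use the values $\theta(s,2s)=\max\{\tfrac23s,s^2\}$ and $\theta(s,1)=\max\{\tfrac s2,\tfrac13\}$.

\begin{theorem}\label{t:incidence}
Let $s,t$ be as above, $C\geq1$ and $\delta\in2^{-\mathbb{N}}$. Let $P,L$ be $(\delta,s,t,C)$-quasi-products, and let $\{F_p\}_{p\in P}$ and $\{G_\ell\}_{\ell\in L}$ be $C$-admissible families. Let $\I(P,L)$ be the set of pairs $p=(x,u)\in P$, $\ell=(y,v)\in L$ satisfying
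\[
|v-F_p(y)|\leq C\delta\quad\text{and}\quad|u-G_\ell(x)|\leq C\delta.
\]
Then $|\I(P,L)|\lesssim_{C,s,t,\epsilon}\delta^{-\theta(s,t)-\epsilon}(|P|+|L|)$ for all $\epsilon>0$.
\end{theorem}

\begin{remark}
The strategy of the proof is due to Orponen and Roy \cite{OR}, who developed it for the Nikod\'ym maximal function with restricted directions. They rescale each tube at its two-ends scale, and use the restriction on the directions to control the Katz--Tao constant of the rescaled family. They then apply the two-ends Furstenberg estimate of Wang and Wu \cite{WW1}.

For straight tubes, $t=1$ and $s\geq\tfrac12$, their bound corresponds to the exponent $s/(1+s)$ in place of $\theta(s,1)$. This would lead to the threshold $1/\sqrt2$ in Theorem \ref{t:regular}(a). To reach $\tfrac23$, we use that the directions are restricted on both sides of the point-curve duality. We select one two-ends scale for $P$ and $L$ together, and rescale parabolically.
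\end{remark}

\begin{remark}
Since our curves are not lines, we use the extension of \cite{WW1,WW2} to transversal families by O'Regan, Wu and Yi \cite{OWY}. Cohen and Dyatlov \cite{CD} recently applied that theorem to an additive energy estimate, in their work on spectral gaps. Two-ends arguments for quasi-products appear in \cite{DO}. The reduction to counting quadruples in Section \ref{s:energy} goes back to \cite{SSS,RSS}, and the linearisation at the square root scale in Section \ref{s:regular} is in the spirit of \cite{HS,KS}.
\end{remark}

\subsection{Paper outline}
Section \ref{s:incidence} contains the proof of Theorem \ref{t:incidence}, and a version of it for measures. Theorem \ref{t:main} is deduced in Section \ref{s:energy}, and Theorem \ref{t:regular} in Section \ref{s:regular}.

\subsection{Notation}
We write $a\lesssim b$ if $a\leq Cb$, where $C$ may depend on the function $f$ and on the fixed exponents and constants, but not on any scale. We write $a\lessapprox b$ if $a\lesssim(\log(1/\delta))^{O(1)}b$. The notation $|\cdot|$ stands for the cardinality of a finite set, or the length of an interval. A measure $\mu$ on $\R$ is \emph{$(\delta,s,C)$-Frostman} if $\mu(I)\leq C|I|^s$ for all intervals with $|I|\geq\delta$. It is \emph{$s$-Frostman} if this holds for some $C$ and all $\delta>0$. Finally, $\widehat\mu(\xi):=\int e^{-2\pi i\xi x}\,d\mu(x)$.

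\section{The incidence theorem}\label{s:incidence}

The following is the main theorem of \cite{OWY}, with the parameters there chosen as $\epsilon=\epsilon_1=\eta$ and $\epsilon_2=\eta^2/4$. For lines it is due to Wang and Wu \cite{WW1,WW2}.

\begin{theorem}\label{t:OWY}
Let $t\in(0,2)$, $C\geq1$ and $\eta\in(0,1)$. The following holds for all sufficiently small $\sigma\in2^{-\mathbb{N}}$. Let $\mathcal{H}$ be a $\sigma$-separated subset of the unit ball of $C^2([-2,2])$. For each $H\in\mathcal{H}$, let $Y(H)$ be a family of at least $l\geq 1$ dyadic $\sigma$-squares in $[-1,1]^2$ which meet the graph of $H$. Assume the following.
\begin{enumerate}
\item[(i)] $\|H-\tilde H\|_{C^2}\leq C(|H(w)-\tilde H(w)|+|H'(w)-\tilde H'(w)|)$ for all $H,\tilde H\in\mathcal{H}$ and $w\in[-2,2]$.
\item[(ii)] Every $C^2$-ball of radius $r\in[\sigma,1]$ contains at most $C(r/\sigma)^t$ elements of $\mathcal{H}$.
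\item[(iii)] Every disc of radius $\sigma^\eta$ meets at most $\sigma^{\eta^2/4}|Y(H)|$ squares of $Y(H)$.
\item[(iv)] Every disc of radius $r\in[\sigma,1]$ meets at most $\gamma(r/\sigma)^{\min\{t,2-t\}}$ squares of $Y(H)$.
\end{enumerate}
Then,
\[
\Big|\bigcup_{H\in\mathcal{H}}Y(H)\Big|\gtrsim\sigma^{t/2+2\eta}\,(l/\gamma)^{1/2}\sum_{H\in\mathcal{H}}|Y(H)|.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:incidence}]
Abbreviate $\theta:=\theta(s,t)$, and fix $\eta:=\min\{\epsilon,1\}/4$. A point $p\in P$ is incident to $O(1)$ elements in each column of $L$. Hence, for every interval $J$ with $|J|\geq\delta$,
\begin{equation}\label{degree}
|\{\ell\in L:\ell\text{ lies above }J\text{ and is incident to }p\}|\lesssim(|J|/\delta)^s.
\end{equation}
The same holds with the roles of $P$ and $L$ reversed. In particular, we may assume that $\delta$ is small. We may also assume that $\I(P,L)\neq\emptyset$.

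We first locate the two-ends scale. For dyadic $\tau\in[\delta,1]$, a \emph{$\tau$-configuration} is a pair of subsets $P'\subset P$ and $L'\subset L$, not both empty, each of which lies above a single dyadic interval of length $\tau$. Its \emph{density} is
\[
d(P',L'):=\frac{|\I(P',L')|}{|P'|+|L'|}.
\]
Choose $\tau$ and a $\tau$-configuration $(P_0,L_0)$ which maximise $\tau^{-\eta}d(P_0,L_0)$. Write $d:=d(P_0,L_0)$ and $N:=|P_0|+|L_0|$. Since $(P,L)$ is a $1$-configuration, $d(P,L)\leq\delta^{-\eta}d$. It therefore suffices to prove that
\begin{equation}\label{goal}
d\lessapprox\delta^{-\theta-2\eta}.
\end{equation}
If $\tau^2\leq\delta^{1-\eta}$, then \eqref{degree} gives $d\lesssim(\tau/\delta)^s\leq\delta^{-s/2-\eta}$, and \eqref{goal} follows. So we assume from now on that
\begin{equation}\label{sigma}
\sigma:=\delta/\tau^2<\delta^\eta.
\end{equation}

Only incidences in $\I_0:=\I(P_0,L_0)$ will be considered below. Let $\deg(p)$ be the number of these which involve $p$. Let $\kappa\in[\sigma^\eta,2\sigma^\eta)$ be dyadic, and put $\chi:=2\kappa^{\eta/2}$. Note that $\delta\leq\kappa\tau\leq\tau$.

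A dyadic interval of length $\kappa\tau$ is \emph{heavy for $p\in P_0$} if more than $\chi\deg(p)$ of the elements incident to $p$ lie above it. An incidence $(p,\ell)$ is \emph{light for $p$} if $\ell$ does not lie above an interval which is heavy for $p$. We define the same notions for $\ell\in L_0$ symmetrically.

\begin{claim}\label{c1}
At most $\tfrac14|\I_0|$ incidences $(p,\ell)$ are light for neither $p$ nor $\ell$.
\end{claim}

\begin{proof}
Every element of $P_0$ or $L_0$ has at most $\chi^{-1}$ heavy intervals. Enumerate them, and fix two indices $i,j\leq\chi^{-1}$. For dyadic intervals $I',J'$ of length $\kappa\tau$, let $P_{I',J'}$ consist of the points $p\in P_0$ above $I'$ whose $i$th heavy interval is $J'$. Let $L_{I',J'}$ consist of the elements $\ell\in L_0$ above $J'$ whose $j$th heavy interval is $I'$.

The sets $P_{I',J'}$ are pairwise disjoint, and so are the sets $L_{I',J'}$. By the maximality of $(P_0,L_0)$, every $\kappa\tau$-configuration has density at most $\kappa^\eta d$. Thus
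\[
\sum_{I',J'}|\I(P_{I',J'},L_{I',J'})|\leq\kappa^\eta dN=\kappa^\eta|\I_0|.
\]
Each incidence in the claim is counted in this sum for some $(i,j)$, and $\chi^{-2}\kappa^\eta=\tfrac14$.
\end{proof}

The hypotheses of the theorem are symmetric in $P$ and $L$. By Claim \ref{c1}, we may therefore assume that at least $\tfrac38|\I_0|$ incidences $(p,\ell)$ are light for $p$. We call these incidences simply \emph{light}. A point $p\in P_0$ is \emph{good} if it has at least $\tfrac18\deg(p)$ light incidences. The good points have at least $\tfrac14dN$ light incidences in total.

We next rescale. Let $J$ be the dyadic $\tau$-interval below $L_0$, and let $y_0$ be its centre. Let $p,p'\in P_0$, and suppose that $|F_p-F_{p'}|\lesssim\tau^2$ at some point of $J$. The first coordinates of $p$ and $p'$ differ by at most $\tau$, so (A3) and (A1) yield
\begin{equation}\label{close}
\|F_p-F_{p'}\|_{C^2}\lesssim\tau,\quad\text{and hence}\quad|F_p-F_{p'}|\lesssim\tau^2\text{ on }[y_0-2\tau,y_0+2\tau].
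\end{equation}
For $k\in\Z$, let $P^k$ be the set of good points with $F_p(y_0)\in[k\tau^2,(k+1)\tau^2)$. Let $L^k\subset L_0$ be the set of elements incident to some point of $P^k$, and put $N_k:=|P^k|+|L^k|$.

By \eqref{close} and $\delta\leq\tau^2$, each $\ell$ belongs to $O(1)$ of the sets $L^k$. So $\sum_kN_k\lesssim N$, and we may fix $k$ with $N_k>0$ such that the points of $P^k$ have $\gtrsim dN_k$ light incidences. Pick $p_0\in P^k$, and define
\[
H_p(w):=\frac{(F_p-F_{p_0})(y_0+\tau w)}{C_1\tau^2},\qquad p\in P^k,\ w\in[-2,2].
\]
By \eqref{close}, the constant $C_1\sim1$ can be chosen so that $\|H_p\|_{C^2}\leq\tfrac12$ for all $p\in P^k$.

\begin{claim}\label{c2}
The functions $H_p$ satisfy condition (i) of Theorem \ref{t:OWY}. Moreover, every $P_1\subset P^k$ has a subset $P_2$ with $|P_2|\gtrsim\tau^s|P_1|$ such that the family $\{H_p\}_{p\in P_2}$ is $\sigma$-separated and satisfies condition (ii).
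\end{claim}

\begin{proof}
Let $h:=H_p-H_{p'}$ and $w\in[-2,2]$. Applying (A1), and then (A2)--(A3) at $y_0+\tau w$, we find
\[
\|h''\|_\infty\lesssim|p-p'|\lesssim\tau^2|h(w)|+\tau|h'(w)|.
\]
Condition (i) now follows from Taylor's formula.

List the columns of $P$ from left to right, and sort them into $n:=\lceil\tau^{-s}\rceil$ classes according to their index modulo $n$. One class contains at least $|P_1|/n$ points of $P_1$. Consider the points $p$ in this class for which $H_p$ lies in a fixed ball of radius $r\in[\sigma,1]$.

For two such points, $|F_p-F_{p'}|\lesssim r\tau^2$ and $|F'_p-F'_{p'}|\lesssim r\tau$ at $y_0$. By (A2), all the points lie above an interval of length $\lesssim r\tau$. The number of columns which they occupy is therefore
\[
\lesssim1+n^{-1}(r\tau/\delta)^s\lesssim(r/\sigma)^s.
\]
By (A3), the points in a single column lie in a segment of length $\lesssim r\tau^2$, so there are $\lesssim(r/\sigma)^{t-s}$ of them. This proves (ii) for the whole class. The case $r=\sigma$ shows that passing to a maximal $\sigma$-separated subfamily costs only a constant factor.
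\end{proof}

We now define the shadings. For an incidence between $p\in P^k$ and $\ell=(y,v)$, put $w_\ell:=(y-y_0)/\tau$. Let $Q(p,\ell)$ be the dyadic $\sigma$-square containing $(w_\ell,H_p(w_\ell))$. Since $|v-F_p(y)|\lesssim\delta=\sigma\tau^2$, the square $Q(p,\ell)$ takes only $O(1)$ values when $\ell$ is fixed and $p$ varies.

Let $\omega(p,Q)$ be the number of light incidences $(p,\ell)$ with $Q(p,\ell)=Q$. For each $p\in P^k$, choose a dyadic $\omega_p\geq1$ such that the squares in
\[
Y(p):=\{Q:\omega_p\leq\omega(p,Q)<2\omega_p\}
\]
account for a proportion $\gtrapprox1$ of the light incidences of $p$. Since $p$ is good,
\begin{equation}\label{degp}
\deg(p)\lessapprox\omega_p|Y(p)|.
\end{equation}
By pigeonholing, there are numbers $\omega,l\geq1$ and a set $P_1\subset P^k$ such that $\omega_p=\omega$ and $l\leq|Y(p)|<2l$ for all $p\in P_1$, and
\begin{equation}\label{pigeon}
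|P_1|\,l\omega\gtrapprox dN_k.\qquad\text{In particular,}\qquad l\omega\gtrapprox d.
\end{equation}
Every square in $\bigcup_{p\in P_1}Y(p)$ arises from at least $\omega$ elements of $L^k$, and every element of $L^k$ gives rise to $O(1)$ squares. Hence
\begin{equation}\label{union}
\Big|\bigcup_{p\in P_1}Y(p)\Big|\lesssim N_k/\omega.
\end{equation}

\begin{claim}\label{c3}
The families $Y(p)$, $p\in P_1$, satisfy conditions (iii) and (iv) of Theorem \ref{t:OWY}, with $\gamma\sim(\omega\tau^s)^{-q}\,l^{1-q}$.
\end{claim}

\begin{proof}
The squares of $Y(p)$ which meet a disc of radius $\sigma^\eta$ come from light incidences $(p,\ell)$ with $\ell$ above $O(1)$ dyadic intervals of length $\kappa\tau$. There are $\lesssim\chi\deg(p)$ such incidences. By \eqref{degp}, the number of squares is $\lessapprox\chi|Y(p)|$. Since $\chi\lesssim\sigma^{\eta^2/2}$, and \eqref{sigma} allows us to absorb the logarithms, (iii) follows.

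By \eqref{degree}, the number of squares of $Y(p)$ which meet a disc of radius $r\in[\sigma,1]$ is
\[
\lesssim\omega^{-1}(r\tau/\delta)^s=(\omega\tau^s)^{-1}(r/\sigma)^s.
\]
It is also at most $2l$. Take the geometric mean of these bounds with weights $q$ and $1-q$. Since $sq=\min\{s,2-t\}\leq\min\{t,2-t\}$, we obtain (iv).
\end{proof}

We apply Theorem \ref{t:OWY} to the family $\{H_p\}_{p\in P_2}$ provided by Claim \ref{c2}. Using \eqref{union} and then \eqref{pigeon}, we obtain
\[
\frac{N_k}{\omega}\gtrsim\sigma^{t/2+2\eta}\,(l\omega\tau^s)^{q/2}\,l\,\tau^s|P_1|\gtrapprox\sigma^{t/2+2\eta}\,(d\tau^s)^{1+q/2}\,\frac{N_k}{\omega}.
\]
Recall from \eqref{theta} that $t/(2+q)\leq\theta$ and $s\leq2\theta$. Therefore
\[
d\lessapprox\tau^{-s}\sigma^{-\theta-2\eta}\leq\tau^{2\theta-s}\delta^{-\theta-2\eta}\leq\delta^{-\theta-2\eta}.
\]
This proves \eqref{goal}, and the theorem.
\end{proof}

\begin{example}
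The term $s/2$ in \eqref{theta} is necessary. Let $F_{(x,u)}(y)=u+xy$ and $G_{(y,v)}(x)=v-xy$. Let $X$ consist of about $\delta^{-s/2}$ equally spaced points filling $[0,\delta^{1/2}]$, and take $P=L=X\times\{0\}$. Then $X$ is a Katz--Tao $(\delta,s,O(1))$-set, and all pairs are incident. So $|\I(P,L)|\sim\delta^{-s/2}(|P|+|L|)$.
\end{example}

\subsection{A version for measures}
In both applications, the incidence relation has the following form. Let $g_1,g_2$ be smooth near a point $(x_0,y_0)$, and assume that
\begin{equation}\label{curv}
g_1g_2\neq0\quad\text{and}\quad\partial_x\partial_y\log|g_1/g_2|\neq0\qquad\text{at }(x_0,y_0).
\end{equation}
Let $\Psi(x,u,y,v,\Delta)$ be smooth in a neighbourhood of $\{x=x_0,\,y=y_0,\,\Delta=0\}$, with
\[
\Psi(x,u,y,v,0)=u\,g_1(x,y)+v\,g_2(x,y).
\]

\begin{corollary}\label{c:measure}
For every compact $K\subset\R^2\setminus\{0\}$ there exists $r_0\in(0,1)$ such that the following holds for $\Delta\in[0,r_0]$, $\delta\in(0,1]$, $C\geq 1$, and $s,t$ as in \eqref{theta}. Let $\mu,\nu$ be $(\delta,s,C)$-Frostman measures supported within distance $r_0$ of $x_0$ and $y_0$, respectively. Let $\{\alpha_x\}$ and $\{\beta_y\}$ be measurable families of $(\delta,t-s,C)$-Frostman measures. Then, for all $\epsilon>0$,
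\begin{equation}\label{measure}
\iint(\alpha_x\times\beta_y)\big(\{(u,v)\in K:|\Psi(x,u,y,v,\Delta)|\leq C\delta\}\big)\,d\mu(x)\,d\nu(y)\lesssim\delta^{t-\theta(s,t)-\epsilon}.
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $\delta$ is small. By compactness, it suffices to treat a small square $K$ around a given point $(u_0,v_0)\neq0$. If $\Psi$ does not vanish at $z_0:=(x_0,u_0,y_0,v_0,0)$, then the sets in \eqref{measure} are empty, once $K$ and $r_0$ are small enough.

Otherwise $u_0v_0\neq0$. By the implicit function theorem, near $z_0$ we have
\[
|\Psi|\sim|v-F(x,u,y,\Delta)|\sim|u-G(y,v,x,\Delta)|
\]
for smooth functions $F$ and $G$. For $\Delta=0$, they are $F=-uh$ and $G=-v/h$, where $h:=g_1/g_2$. At $z_0$ we therefore have $\partial_uF\neq0$, and the Jacobian of $(x,u)\mapsto(F,\partial_yF)$ equals
\[
u(h_xh_y-hh_{xy})=-uh^2\,\partial_x\partial_y\log|h|\neq0.
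\]
Consequently, the functions $y\mapsto F(x,u,y,\Delta)$ satisfy (A1)--(A3) in a small cube around $z_0$, uniformly in $\Delta$. The same argument applies to $G$. After shrinking $K$ and $r_0$, a translation and a fixed dilation give two admissible families. These operations, and rounding $\delta$ to a dyadic number, only affect the constants.

It remains to replace measures by finite sets. Let $\lambda$ be a measure of total mass $M$ on a bounded interval, and let $c>0$. Let $\phi\colon[0,M)\to\R$ be the non-decreasing map which pushes Lebesgue measure to $\lambda$. For $\xi$ uniformly distributed in $[0,1)$, consider the random set $X:=\phi(c(\Z+\xi)\cap[0,M))$. Then
\[
\lambda=c\,\mathbb{E}\sum_{x\in X}\boldsymbol{\delta}_x,\qquad\text{and}\qquad|X\cap I|\leq1+\lambda(I)/c\quad\text{for all intervals }I,
\]
where $\boldsymbol{\delta}_x$ is the Dirac mass at $x$.

Apply this independently to $\mu$ and $\nu$ with $c=\delta^s$. Then, for each selected $x$ and $y$, apply it independently with $c=\delta^{t-s}$ to $\alpha_x$ and $\beta_y$, restricted to the sides of $K$. We obtain random $(\delta,s,t,O(1))$-quasi-products $P$ and $L$, of cardinality $\lesssim\delta^{-t}$. The left hand side of \eqref{measure} is $\lesssim\delta^{2t}\,\mathbb{E}|\I(P,L)|$, so Theorem \ref{t:incidence} completes the proof.
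\end{proof}

\section{The energy estimate}\label{s:energy}

\begin{prop}\label{p:energy}
Let $f$ be smooth near $(x_0,y_0)$, with $\mathcal{K}_f(x_0,y_0)\neq0$. There exists $r_1>0$ such that the following holds for $s\in(0,1)$ and $\delta\in(0,1]$. If $\mu,\nu$ are $(\delta,s,C)$-Frostman measures supported within distance $r_1$ of $x_0$ and $y_0$, then
\begin{equation}\label{energy}
(\mu\times\nu\times\mu\times\nu)\big(\{|f(x,y)-f(x',y')|\leq\delta\}\big)\lesssim\delta^{2s-\theta(s,2s)-\epsilon},\qquad\epsilon>0.
\end{equation}
\end{prop}

\begin{proof}
Write $\theta:=\theta(s,2s)$, and define
\[
\Psi(x,u,y,v,\Delta):=\int_0^1(uf_x+vf_y)(x+a\Delta u,\,y+a\Delta v)\,da.
\]
Then $\Delta\Psi=f(x+\Delta u,y+\Delta v)-f(x,y)$, and \eqref{curv} holds with $(g_1,g_2)=(f_x,f_y)$. Let $r_0$ be given by Corollary \ref{c:measure} for $K:=\{\tfrac12\leq\max\{|u|,|v|\}\leq1\}$, and put $r_1:=r_0/2$.

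We split the quadruples according to the size of $D:=\max\{|x-x'|,|y-y'|\}\leq r_0$. Those with $D\leq2\delta$ have measure $\lesssim\delta^{2s}$. Each remaining quadruple satisfies $\Delta/2\leq D\leq\Delta$ for some $\Delta=2^{-j}r_0\geq\delta$.

Fix such a $\Delta$. Let $\alpha_x$ be the image of $\Delta^{-s}\mu$ under $x'\mapsto(x'-x)/\Delta$, and define $\beta_y$ similarly from $\nu$. The measures $\mu,\nu,\alpha_x,\beta_y$ are all $(\delta/\Delta,s,C)$-Frostman. In the new variables, the inequality in \eqref{energy} reads $|\Psi|\leq\delta/\Delta$. By Corollary \ref{c:measure} with $t=2s$, the quadruples associated with $\Delta$ have measure
\[
\lesssim\Delta^{2s}(\delta/\Delta)^{2s-\theta-\epsilon}\leq\Delta^\theta\,\delta^{2s-\theta-\epsilon}.
\]
Summing over $\Delta$ gives \eqref{energy}.
\end{proof}

\begin{remark}
Let $s\leq\tfrac23$, and let $A,B$ be Katz--Tao $(\delta,s,C)$-sets within distance $r_1$ of $x_0$ and $y_0$. Apply Proposition \ref{p:energy} to their counting measures, multiplied by $\delta^s$. It follows that $|f(x,y)-f(x',y')|\leq\delta$ has $\lesssim\delta^{-8s/3-\epsilon}$ solutions in $(A\times B)^2$. This is the discretised form of the bound $n^{8/3}$ in \cite{RSS}.
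\end{remark}

\begin{proof}[Proof of Theorem \ref{t:main}]
The claimed bound is continuous in $s$, so we may assume that $A$ and $B$ have dimension strictly larger than $s$. By Frostman's lemma \cite{Ma}, there are non-zero $s$-Frostman measures $\mu,\nu$ whose supports are compact subsets of $A$ and $B$.

These supports are uncountable. Applying the identity theorem in each variable, we see that $\mathcal{K}_f\not\equiv0$ cannot vanish on all of $\spt\mu\times\spt\nu$. Pick $(x_0,y_0)\in\spt\mu\times\spt\nu$ with $\mathcal{K}_f(x_0,y_0)\neq0$, and restrict $\mu$ and $\nu$ to the closed $r_1$-neighbourhoods of $x_0$ and $y_0$.

The measure $\m:=f_*(\mu\times\nu)$ is non-zero and supported in $f(A\times B)$. By \eqref{energy}, it has finite Riesz energy of every positive order smaller than $2s-\theta(s,2s)$. Hence
\[
\Hd f(A\times B)\geq2s-\theta(s,2s)=\min\{\tfrac43s,\,s(2-s)\}.\qedhere
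\]
\end{proof}

\section{Sets with equal Hausdorff and packing dimension}\label{s:regular}

Let $f$ be smooth near a point $(x_0,y_0)$ with $\mathcal{K}_f(x_0,y_0)\neq0$. Let $s\in(0,1)$, and let $\mu,\nu$ be $s$-Frostman probability measures supported near $x_0$ and $y_0$. Given a small $\rho>0$, we let $I$ and $J$ range over the intervals $[k\rho,(k+1)\rho)$, $k\in\Z$, with $\mu(I)>0$ and $\nu(J)>0$. Then
\[
\m:=f_*(\mu\times\nu)=\sum_{I,J}\m_{I,J},\quad\text{where}\quad\m_{I,J}:=f_*(\mu|_I\times\nu|_J).
\]
Each $\m_{I,J}$ is supported in an interval of length $\lesssim\rho$. In this section, $\theta:=\theta(s,1)=\max\{\tfrac s2,\tfrac13\}$.

\begin{prop}\label{p:fourier}
There exists $r_2>0$, depending only on $f$ and $(x_0,y_0)$, such that the following holds if $\mu,\nu$ are supported within distance $r_2$ of $x_0$ and $y_0$. For $1\leq R\leq\rho^{-1}$ and $\epsilon>0$,
\begin{equation}\label{fourier}
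\rho\sum_{I,J}\int_{R/2\leq\rho|\zeta|\leq2R}|\widehat{\m_{I,J}}(\zeta)|^2\,d\zeta\lesssim\rho^{2s}R^{1+\theta-2s+\epsilon}.
\end{equation}
\end{prop}

\begin{proof}
For any fixed $R_0\geq1$, the bound $|\widehat{\m_{I,J}}|\leq\mu(I)\nu(J)$ gives
\begin{equation}\label{low}
\rho\sum_{I,J}\int_{\rho|\zeta|\leq R_0}|\widehat{\m_{I,J}}(\zeta)|^2\,d\zeta\lesssim\sum_{I,J}\mu(I)^2\nu(J)^2\lesssim\rho^{2s}.
\end{equation}
So we may assume that $R$ is larger than a constant.

Pick $x_I\in I\cap\spt\mu$ and $y_J\in J\cap\spt\nu$. Let $\mu^I$ be the image of $\mu|_I$ under $x\mapsto(x-x_I)/\rho$, and define $\nu^J$ similarly. Both are supported in $[-1,1]$. Below, $f_x$ and $f_y$ are evaluated at $(x_I,y_J)$. By Taylor's formula,
\[
f(x_I+\rho a,y_J+\rho b)=f(x_I,y_J)+\rho af_x+\rho bf_y+\rho^2E(a,b),
\]
where the derivatives of $E$ of each order are uniformly bounded on $[-2,2]^2$.

In \eqref{fourier} we have $\rho^2|\zeta|\leq2$. Multiply $e^{-2\pi i\zeta\rho^2E}$ by a cut-off which equals $1$ on $[-1,1]^2$ and is supported in $(-2,2)^2$, and expand the product in a Fourier series of period $4$. The coefficients are $O((1+|j|+|k|)^{-3})$, uniformly in $\zeta,I,J$. By Cauchy--Schwarz,
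\[
|\widehat{\m_{I,J}}(\zeta)|^2\lesssim\sum_{j,k\in\Z}(1+|j|+|k|)^{-3}\,|\widehat{\mu^I_j}(\rho\zeta f_x)|^2\,|\widehat{\nu^J_k}(\rho\zeta f_y)|^2,
\]
where $d\mu^I_j(a):=e^{\pi ija/2}\,d\mu^I(a)$, and $\nu^J_k$ is defined similarly. It is thus enough to bound
\begin{equation}\label{Sigma}
\Sigma:=\sum_{I,J}\int_{R/2\leq|\xi|\leq2R}|\widehat{\mu^I_j}(\xi f_x)|^2\,|\widehat{\nu^J_k}(\xi f_y)|^2\,d\xi
\end{equation}
by the right hand side of \eqref{fourier}, uniformly in $j$ and $k$. Fix $j,k$, and write
\[
W_I(m):=\sup_{[m,m+1]}|\widehat{\mu^I_j}|^2\quad\text{and}\quad W'_J(m):=\sup_{[m,m+1]}|\widehat{\nu^J_k}|^2,\qquad m\in\Z.
\]

\begin{claim}\label{c4}
If $T$ is an interval of length $r\geq1$, then $\sum_{m\in T}W_I(m)\lesssim\mu(I)\rho^sr^{1-s}$. The analogous bound holds for $W_J'$.
\end{claim}

\begin{proof}
Let $\lambda$ be a complex measure with $|\lambda|\leq\mu^I$, and let $T'$ be an interval of length $\sim r$. We show that
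\begin{equation}\label{window}
\int_{T'}|\widehat\lambda|^2\lesssim\mu(I)\rho^sr^{1-s}.
\end{equation}
After modulating $\lambda$, we may assume that $T'$ is centred at $0$. Choose $\psi\geq0$ supported in an interval of length $\lesssim1/r$, with $\int\psi=1$, $\psi\lesssim r$, and $|\widehat\psi|\geq\tfrac12$ on $T'$. By Plancherel's theorem and the Frostman condition,
\[
\int_{T'}|\widehat\lambda|^2\lesssim\|\mu^I*\psi\|_2^2\leq\|\mu^I*\psi\|_1\|\mu^I*\psi\|_\infty\lesssim\mu(I)\cdot r(\rho/r)^s.
\]
This proves \eqref{window}.

Next, $W_I(m)\lesssim\int_m^{m+1}(|g|^2+|g'|^2)$ for $g:=\widehat{\mu^I_j}$. The claim follows by applying \eqref{window} to the measures $d\mu_j^I(a)$ and $a\,d\mu^I_j(a)$.
\end{proof}

By Claim \ref{c4}, the measures
\[
\alpha_{x_I}:=\frac{R^{s-1}}{\mu(I)\rho^s}\sum_{m\in\Z}W_I(m)\boldsymbol{\delta}_{m/R}\quad\text{and}\quad\beta_{y_J}:=\frac{R^{s-1}}{\nu(J)\rho^s}\sum_{m\in\Z}W'_J(m)\boldsymbol{\delta}_{m/R}
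\]
are $(R^{-1},1-s,O(1))$-Frostman. Since $\rho\leq R^{-1}$, the measures $\sum_I\mu(I)\boldsymbol{\delta}_{x_I}$ and $\sum_J\nu(J)\boldsymbol{\delta}_{y_J}$ are $(R^{-1},s,O(1))$-Frostman.

The integrand in \eqref{Sigma} is at most $W_I(m)W'_J(n)$, where $m:=\lfloor\xi f_x\rfloor$ and $n:=\lfloor\xi f_y\rfloor$. Each pair $(m,n)$ arises from a set of frequencies $\xi$ of measure $O(1)$. The point $(u,v):=(m/R,n/R)$ satisfies
\[
|uf_y-vf_x|\lesssim R^{-1}.
\]
For $R$ large and $r_2$ small, it also lies in the annulus $K$ with radii $\tfrac18|\nabla f(x_0,y_0)|$ and $8|\nabla f(x_0,y_0)|$.

We now apply Corollary \ref{c:measure} with $\Psi:=uf_y-vf_x$, $t=1$ and $\delta=R^{-1}$. Condition \eqref{curv} holds for $(g_1,g_2)=(f_y,-f_x)$. For $r_2\leq r_0$, we conclude that
\begin{align*}
\Sigma&\lesssim\rho^{2s}R^{2-2s}\sum_{I,J}\mu(I)\nu(J)\,(\alpha_{x_I}\times\beta_{y_J})\big(\{(u,v)\in K:|\Psi|\lesssim R^{-1}\}\big)\\
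&\lesssim\rho^{2s}R^{2-2s}\cdot R^{-1+\theta+\epsilon},
\end{align*}
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:regular}]
Denote the common dimension of $A$ and $B$ by $s_0$, and let $s<s_0<S$ be close to $s_0$. Choose $s$-Frostman measures $\mu,\nu$ with compact supports in $A$ and $B$.

Since $\Pd A<S$, the set $A$ is covered by countably many compact sets of upper box dimension less than $S$, see \cite{Ma}. Restrict $\mu$ to one of these which has positive measure, and treat $\nu$ in the same way. As in the proof of Theorem \ref{t:main}, we then restrict $\mu$ and $\nu$ to the $r_2$-neighbourhoods of points $x_0,y_0$ with $\mathcal{K}_f(x_0,y_0)\neq0$, and normalise.

Now Proposition \ref{p:fourier} applies, $\m$ is a probability measure supported in $f(A\times B)$, and at every scale $\rho$ the number of pairs $(I,J)$ is $\lesssim\rho^{-2S}$. Write
\[
\varsigma:=4s-2S-\theta.
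\]
As $s,S\to s_0$, we have $\varsigma\to2s_0-\max\{\tfrac{s_0}2,\tfrac13\}$.

\medskip\noindent\emph{Part (a).}
Since $s_0>\tfrac23$, we can arrange that $\varsigma>1$. Let $\Pi_j$ be a smooth Littlewood--Paley projection to the frequencies $2^{j-1}\leq|\zeta|\leq2^{j+1}$, and take $\rho:=2^{-j/2}$. Its kernel decays rapidly at scale $\rho^2$, so
\[
\|\Pi_j\m_{I,J}\|_1\lesssim\rho^{1/2}\|\Pi_j\m_{I,J}\|_2+\rho\,\mu(I)\nu(J).
\]
We sum over $(I,J)$, use Cauchy--Schwarz, and apply \eqref{fourier} with $R=\rho^{-1}$. This yields
\[
\|\Pi_j\m\|_1\lesssim\big(\rho^{-2S}\cdot\rho^{4s-1-\theta-\epsilon}\big)^{1/2}+\rho=\rho^{(\varsigma-1-\epsilon)/2}+\rho.
\]
For $\epsilon<\varsigma-1$, this is summable in $j$. Therefore $\m\in L^1(\R)$, and $f(A\times B)$ has positive measure.

\medskip\noindent\emph{Part (b).}
Now $s<\tfrac23$, so $\theta=\tfrac13$, $1+\theta-2s>0$ and $\varsigma<1$. It suffices to show that $\Hd\spt\m\geq\varsigma$, and we may assume that $\varsigma>0$. Fix $\epsilon<\varsigma/2$, and put $\varsigma':=\varsigma-2\epsilon$.

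Let $\varphi\geq0$ be a Schwartz function with $\varphi\geq1$ on $[-1,1]$ and $\spt\widehat\varphi\subset[-1,1]$. For $\rho=2^{-j}$, write $\varphi_j(z):=\rho^{-2}\varphi(\rho^{-2}z)$. Summing \eqref{fourier} over dyadic $R\leq\rho^{-1}$ and adding \eqref{low}, we get
\begin{equation}\label{L2}
\rho\sum_{I,J}\|\m_{I,J}*\varphi_j\|_2^2\lesssim\rho^{4s-1-\theta-\epsilon}.
\end{equation}

Let $Z_j$ be the union of the dyadic $\rho^2$-intervals $Q$ with $\m(Q)>\rho^{\varsigma'}\m(Q^*)$, where $Q^*$ is the dyadic $\rho$-interval containing $Q$. Each $Q^*$ contains at most $\rho^{-\varsigma'}$ such intervals, so $\lesssim\rho^{-\varsigma'}$ of them meet $\spt\m_{I,J}$. Since $\m_{I,J}(Q)\leq\int_Q\m_{I,J}*\varphi_j$, it follows that
\[
\m_{I,J}(Z_j)\lesssim(\rho^{2-\varsigma'})^{1/2}\|\m_{I,J}*\varphi_j\|_2.
\]
By Cauchy--Schwarz and \eqref{L2},
\[
\m(Z_j)^2\lesssim\rho^{1-\varsigma'}\cdot\rho^{-2S}\cdot\rho^{4s-1-\theta-\epsilon}=\rho^{\epsilon}.
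\]
By the Borel--Cantelli lemma, $\m$-almost every $z$ lies in only finitely many of the sets $Z_j$.

Fix such a point $z$. Let $Q_n$ be the dyadic interval of length $2^{-n}$ containing $z$, and put $a_n:=2^{n\varsigma'}\m(Q_n)$. Then $a_{2j}\leq a_j$ for all large $j$, and always $a_{2j+1}\leq2a_{2j}$. Hence $a_n\leq2a_{\lfloor n/2\rfloor}$ for large $n$, which implies $a_n=O_z(n)$. In other words,
\[
\m(Q_n)\leq C_z\,n\,2^{-n\varsigma'},\qquad n\geq1.
\]
The mass distribution principle gives $\Hd\spt\m\geq\varsigma'$. Letting $\epsilon\to0$, and then $s,S\to s_0$, completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CD} A. Cohen and S. Dyatlov. A $1/40$ spectral gap for surfaces with $\delta=1/2$. arXiv:2609.30261, 2026.

\bibitem{DO} C. Demeter and W. O'Regan. Incidence estimates for quasi-product sets and applications. Preprint.

\bibitem{ER} G. Elekes and L. R\'onyai. A combinatorial problem on polynomials and rational functions. \emph{J. Combin. Theory Ser. A}, 89, 2000.

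\bibitem{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.}, 175, 2012.

\bibitem{KS} T. Keleti and P. Shmerkin. New bounds on the dimensions of planar distance sets. \emph{Geom. Funct. Anal.}, 29, 2019.

\bibitem{Ma} P. Mattila. \emph{Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem{OWY} W. O'Regan, S. Wu, and G. Yi. Two-ends Furstenberg inequality for transversal families and applications to Fourier decay. arXiv:2607.08461, 2026.

\bibitem{OR} T. Orponen and H. Roy. Nikod\'ym maximal function with restricted directions. arXiv:2601.19631, 2026.

\bibitem{Ph} M.-Q. Pham. On Hausdorff dimensions of $k$-point configuration sets and Elekes--R\'onyai type theorems. Preprint.

\bibitem{RSS} O. E. Raz, M. Sharir, and J. Solymosi. Polynomials vanishing on grids: the Elekes--R\'onyai problem revisited. \emph{Amer. J. Math.}, 138, 2016.

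\bibitem{RZ} O. E. Raz and J. Zahl. On the dimension of exceptional parameters for nonlinear projections, and the discretized Elekes--R\'onyai theorem. \emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem{SSS} M. Sharir, A. Sheffer, and J. Solymosi. Distinct distances on two lines. \emph{J. Combin. Theory Ser. A}, 120, 2013.

\bibitem{Sh} P. Shmerkin. A non-linear version of Bourgain's projection theorem. \emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem{SZ} J. Solymosi and J. Zahl. Improved Elekes--Szab\'o type estimates using proximity. \emph{J. Combin. Theory Ser. A}, 201, 2024.

\bibitem{WW1} H. Wang and S. Wu. Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities. arXiv:2411.08871, 2024.

\bibitem{WW2} H. Wang and S. Wu. Two-ends Furstenberg estimates in the plane. \emph{Math. Ann.}, 395, Article 91, 2026.

\end{thebibliography}

\end{document}
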